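\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mydef}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Stab}{\operatorname{Stab}}

\begin{document}
\title{Entropy along Unstable Subgroups for $\Gamma\backslash G$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, barring an algebraic obstruction, the entropy of an ergodic measure for a single diagonal element determines its entropy along every invariant subgroup of the unstable horospherical group. For the singular diagonal flow on the space of three-dimensional lattices no obstruction occurs. We deduce a Kaplan--Yorke formula, a slicing theorem valid for every line, and a sharp relation between escape of mass and entropy along a line.
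\end{abstract}
\maketitle

\section{Introduction}
Let a diagonal element act on a homogeneous space, preserving a probability measure of less than maximal entropy. In which of the expanded directions is the entropy missing? A single diagonal element has a great many invariant measures, so one might expect that the loss can be distributed at will. We will see that this is not so. Unless there is an algebraic obstruction, every expanded subgroup that carries any entropy at all suffers the entire loss.

One reason to ask this question comes from escape of mass. Let $X=\SL_3(\Z)\backslash\SL_3(\R)$, and let $X_{\ge M}$ be the set of lattices which have a nonzero vector of length at most $1/M$ or a rational plane of covolume at most $1/M$. M.~Einsiedler and S.~Kadyrov proved the following in \cite{EinKad}.

\begin{thm}\label{thm:EK}
Let $T$ be right multiplication by $\operatorname{diag}(e^{1/2},e^{1/2},e^{-1})$ on $X$. There is a positive function $\varphi(M)$, tending to $0$ as $M\to\infty$, such that
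$$h_\mu(T)\le 3-\mu(X_{\ge M})+\varphi(M)$$
for all large $M$ and all $T$-invariant probability measures $\mu$.
\end{thm}

Their method also gives the sharp upper bound for the dimension of the set of singular pairs. For other flows on spaces of lattices see \cite{KKLM,Mor,Sol}. These results concern the full unstable horospherical group. If the parameters are restricted to an affine subspace, as in \cite{ShaYan}, then the relevant quantity is the entropy along a subgroup, which we now define.

Let $G\subset\SL_d(\R)$ be the identity component of a real algebraic group with simple Lie algebra, let $\Gamma<G$ be a discrete subgroup, and let $X=\Gamma\backslash G$. Let $\alpha=\exp(\mathbf a)$, where $\mathbf a\in\Lie G$ is nonzero and diagonalizable over $\R$. We put $T(x)=x\alpha$ and $\theta(g)=\alpha^{-1}g\alpha$, so that $T(xg)=T(x)\theta(g)$. The unstable and stable subgroups are
\begin{align*}
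U=U^+&=\{g\in G:\theta^n(g)\to1\text{ as }n\to-\infty\},\\
U^-&=\{g\in G:\theta^n(g)\to1\text{ as }n\to\infty\}.
\end{align*}

\begin{mydef}
A subgroup $V\subset U$ is \emph{admissible} if it is closed, connected and $\theta$-invariant. We write $\lambda(V)=\log\det(\theta|_{\Lie V})$. For a $T$-invariant probability measure $\mu$ with leafwise measures $\mu_x^V$, the \emph{entropy along $V$} is
\begin{equation}\label{eqn:def}
h_\mu(T,V)=\int\lim_{n\to\infty}-\frac1n\log\mu_x^V(\theta^{-n}(B))\,d\mu(x),
\end{equation}
where $B$ is any bounded neighborhood of $1$ in $V$.
\end{mydef}

One has $0\le h_\mu(T,V)\le\lambda(V)$ and $h_\mu(T,U)=h_\mu(T)$. Our first main theorem makes no assumption on the measure beyond ergodicity.

\begin{thm}\label{thm:prime}
Let $d$ be a prime, let $X=\SL_d(\Z)\backslash\SL_d(\R)$, and let $\alpha=\operatorname{diag}(e^{a_1},\dots,e^{a_d})\in\SL_d(\R)$. Assume that $\sum_{i\in I}a_i\neq0$ for every nonempty proper subset $I\subset\{1,\dots,d\}$. Then every ergodic $T$-invariant probability measure $\mu$ and every admissible $V$ satisfy
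\begin{equation}\label{eqn:main}
h_\mu(T,V)=\max\big\{0,\ \lambda(V)-\lambda(U)+h_\mu(T)\big\}.
\end{equation}
\end{thm}

For general $G$, $\Gamma$ and $\alpha$ we have to exclude measures coming from subgroups. For example, let $\alpha=\operatorname{diag}(e,1,e^{-1})$, and let $\SL_2(\R)<\SL_3(\R)$ act on the first and third coordinates. If $\mu$ is the Haar measure on a closed finite volume orbit of this group and $V=U\cap\SL_2(\R)$, then the two sides of \eqref{eqn:main} are $2$ and $0$.

For an ergodic $\mu$, the Zariski closures of the supports of $\mu_x^{U^+}$ and $\mu_x^{U^-}$ are subgroups $U_\mu^+$ and $U_\mu^-$ which almost surely do not depend on $x$, see Lemma~\ref{lem:support}.

\begin{mydef}
An ergodic measure $\mu$ is \emph{Zariski dense} if $U^+_\mu$ and $U^-_\mu$ generate $G$.
\end{mydef}

This is automatic if $h_\mu(T)>\lambda(U)-\lambda_-$, where $\lambda_-$ is the smallest positive Lyapunov exponent, since then $U_\mu^\pm=U^\pm$. Our second main theorem is the following.

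\begin{thm}\label{thm:dense}
Let $G$ and $\alpha$ be as above and let $\Gamma<G$ be any discrete subgroup. Then \eqref{eqn:main} holds for every Zariski dense ergodic $T$-invariant probability measure $\mu$ and every admissible $V$.
\end{thm}

As a first consequence we obtain the formula of Kaplan and Yorke in the unstable direction, with no smoothness or Gibbs property assumed of $\mu$. Let $\lambda_1>\dots>\lambda_r$ be the positive Lyapunov exponents, with multiplicities $d_1,\dots,d_r$. Let $V_i$ be the admissible subgroup corresponding to $\lambda_1,\dots,\lambda_i$, and put
$$\gamma_i=\big(h_\mu(T,V_i)-h_\mu(T,V_{i-1})\big)/\lambda_i.$$
These are the partial dimensions of Ledrappier and Young \cite{LedYou}, who showed on compact manifolds that $\sum\gamma_i$ is the dimension of $\mu_x^U$.

\begin{cor}\label{cor:KY}
In the situation of either main theorem, $\gamma_i>0$ implies $\gamma_j=d_j$ for all $j>i$. Thus $\sum\gamma_i$ takes the largest value compatible with $0\le\gamma_i\le d_i$ and $\sum\gamma_i\lambda_i=h_\mu(T)$.
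\end{cor}

The map of Theorem~\ref{thm:EK} is covered by Theorem~\ref{thm:prime}. There $U\cong\R^2$, and every line through the origin is admissible.

\begin{cor}\label{cor:mass}
Let $X$ and $T$ be as in Theorem~\ref{thm:EK} and let $V\subset U$ be a line. Every ergodic $\mu$ satisfies $h_\mu(T,V)=\max\{0,h_\mu(T)-\frac32\}$. If $\mu_i$ are $T$-invariant probability measures with $h_{\mu_i}(T,V)\ge c$, then every weak$^*$ limit has mass at least $c-\frac12$. This is sharp for $\frac12<c<\frac32$.
\end{cor}

Marstrand's theorem bounds the dimension of almost every slice of a planar set. For invariant sets we obtain the corresponding bound with no exceptional slices.

\begin{cor}\label{cor:slice}
Let $X$ and $T$ be as in Theorem~\ref{thm:EK}, and let $F\subset X$ be compact with $T(F)\subset F$. For every $x\in X$ and every line $V\subset U$, each bounded part of $\{v\in V:xv\in F\}$ has upper box dimension at most
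$$\max\big\{0,\ \tfrac23h_{\rm top}(T|_F)-1\big\}.$$
In particular, for large $M$, the set of $v\in V$ for which the forward orbit of $xv$ is bounded and eventually stays in $X_{\ge M}$ has Hausdorff dimension at most $\frac13+\frac23\varphi(M)$.
\end{cor}

Although it concerns a single element, Theorem~\ref{thm:prime} contains the measure classification of Einsiedler, Katok and Lindenstrauss \cite{EKL} for primes $d\ge3$. Indeed, let $\mu$ be invariant and ergodic under the full diagonal group, with positive entropy for some element. We may take this element as in the theorem. By \cite{EinKat}, the loss $\lambda(U)-h_\mu(T)$ is the sum of the losses along the root groups in $U$. One of them has positive entropy, so by \eqref{eqn:main}, applied to the $T$-ergodic components, it carries the entire loss. Any other root group in $U$ then has no loss, hence positive entropy, hence also carries the entire loss. So the loss is zero, and $\mu$ is the Haar measure by \cite{MarTom}.

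For a single element and a general measure, the earlier results known to us are inequalities of Ledrappier--Young type and descriptions of the extreme cases \cite{LedYou,MarTom,LedXie}. Dufloux \cite{Duf} studied $h_\mu(T,V)$ for Bowen--Margulis--Sullivan measures in rank one. The closest analogues of \eqref{eqn:main} are in fractal geometry. They are Hochman's theorem on self-similar measures \cite{Hoc}, its extension to ergodic measures by Jordan and Rapaport \cite{JorRap}, and the results of \cite{HocRap,LPX} on self-affine and stationary measures in the plane. Corollary~\ref{cor:slice} is an analogue of Furstenberg's slicing conjecture \cite{Fur}, proved by Shmerkin \cite{Shm} and Wu \cite{Wu}.

We use several ideas from elsewhere. The principle that a drop in dimension forces superexponentially close coincidences is Hochman's, although we do not need his inverse theorem. The limit measures of \S~\ref{sec:trans} are a variant of Furstenberg's sceneries (compare \cite{BKPW}), and we treat their invariance groups as in \cite{EinKat}. The divergence of nearby leaves in the direction of the normalizer goes back to Ratner \cite{Rat}. Its use together with recurrence is the low entropy method of Lindenstrauss \cite{Lin,EKL}, and quantitative recurrence was added to it in \cite{EinLin3}. That method needs a second, commuting diagonal element in order to compare nearby leaves. We replace that element by a count of Bowen balls.

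Section~\ref{sec:prelim} collects preliminaries and contains the deductions of Corollaries~\ref{cor:KY} and~\ref{cor:mass}. In \S~\ref{sec:trans} we show that a failure of \eqref{eqn:main} produces what we call a rigid subgroup. In \S~\ref{sec:mainprop} we prove that the returns of an orbit of a rigid subgroup are nearly algebraic. This leads to the main theorems in \S~\ref{sec:mainthm}. Corollary~\ref{cor:slice} is proved in \S~\ref{sec:slice}.

\section{Preliminaries}\label{sec:prelim}
Unless stated otherwise, $\mu$ is an ergodic $T$-invariant probability measure. We abbreviate $h(V)=h_\mu(T,V)$ and call $D(V)=\lambda(V)-h(V)$ the \emph{defect} of $V$. The notation $A\ll B$ means that $A/B$ is bounded independently of the parameters being varied.

\subsection{The group $G$}\label{sec:group}
We fix a left-invariant Riemannian metric $\dist$ on $G$ and write $B_r^V=\{v\in V:\dist(v,1)<r\}$. There is a constant $C_0\ge2$ such that, whenever $A\subset G$ has diameter at most $1$, the set $A\alpha$ can be split into $C_0$ sets of diameter at most $1$.

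A vector $\mathbf z\in\Lie G$ has \emph{weight} $\beta$ if $\theta\mathbf z=e^\beta\mathbf z$. Let $\lambda_-$ and $\lambda_+$ be the smallest and the largest positive weight. Let $P$ be the product of $U^-$ and the centralizer of $\alpha$. Then $UP$ is open in $G$, and $\theta^k(p)\to1$ as $p\to1$ in $P$, uniformly in $k\ge0$.

If $V\subsetneq V'$ are admissible, then the normalizer of $V$ in $V'$ is admissible and strictly larger than $V$. Adding one weight vector at a time, we can therefore join $V$ to $V'$ by a chain of admissible groups, each normal of codimension one in the next.

A \emph{polynomial} on $V$ or on $G$ is the restriction of a polynomial in the matrix entries. The polynomials of degree at most $r$ form a finite-dimensional space, invariant under translations and under $\theta$. For a polynomial $f$ on $V$ we put $\|f\|=\sup_{B_1^V}|f|$.

We will use the following remark twice. Let $\theta$ act on a finite-dimensional space, diagonalizably and with positive eigenvalues, and let $L_x$ be a measurable family of subspaces with $L_{Tx}=\theta L_x$. Every forward orbit in the Grassmannian converges to a fixed point. So by Poincar\'e recurrence and ergodicity, $L_x$ is almost surely equal to one $\theta$-invariant subspace.

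\subsection{Leafwise measures and entropy}\label{sec:entropy}
The facts in this paragraph and the next can be found in \cite[\S\S~6--7]{EinLin}; see also \cite[\S~9]{MarTom}. For any $T$-invariant probability measure, $\mu_x^V$ is a Radon measure on $V$, defined up to a scalar, with $1$ in its support. On a set of full measure one has
\begin{equation}\label{eqn:leaf}
\mu^V_{Tx}\propto\theta_*\mu_x^V\quad\text{and}\quad\mu^V_{xv}\propto(v^{-1})_*\mu_x^V,
\end{equation}
the latter whenever $x$ and $xv$ both lie in this set. The limit in \eqref{eqn:def} exists almost everywhere and equals the entropy along $V$ of the ergodic component of $x$.

For ergodic $\mu$ there is a measurable partition $\xi$ with the following properties. The partition $T^{-1}\xi$ refines $\xi$. For almost every $x$, the map $u\mapsto xu$ is injective on $U$, and $\xi(x)=xB_x$ for a bounded neighborhood $B_x$ of $1$ in $U$. Let $\xi^V$ be the partition with atoms $x(B_x\cap V)$, which we call \emph{plaques}, and let $\xi_n^V=T^n\xi^V$ for $n\in\Z$. The atoms $\xi_n^V(x)$ increase to $xV$. The conditional measures $\mu_x^{\xi_n^V}$ are normalized restrictions of $\mu_x^V$, and
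$$H_\mu(T^{-n}\xi\,|\,\xi^V)=nh(V)\qquad(n\ge1).$$

The next lemma is of Ledrappier--Young type and gives the inequality $\ge$ in \eqref{eqn:main}.

\begin{lem}\label{lem:monotone}
If $V\subset V'$ are admissible, then $D(V)\le D(V')$.
\end{lem}
\begin{proof}
We may assume that $V$ is normal in $V'$ and that $V'/V\cong\R$, with weight $\beta$. A measurable choice of a base point in each atom of $\xi^{V'}$ gives a coordinate $t:X\to\R$ whose fibers cut $\xi^{V'}$ into $\xi^V$. Let $\mathcal J_n$ be the partition according to $\lfloor e^{\beta n}t\rfloor$. By the chain rule and invariance,
\begin{equation}\label{eqn:chain}
H_\mu(T^{-n}\xi\,|\,\xi^{V'}\vee\mathcal J_n)=\sum_{k=0}^{n-1}H_\mu(T^{-1}\xi\,|\,\xi^{V'}\vee T^k\mathcal J_n).
\end{equation}
On an atom of $\xi^{V'}$, the partition $T^k\mathcal J_n$ divides the values of $t$ into intervals of length $e^{-\beta(n-k)}$. A fixed finite partition into intervals whose endpoints have mass zero thus has conditional entropy tending to $0$, given $T^k\mathcal J_n$, as $n-k\to\infty$. Such finite partitions generate $\xi^V$ on the atom. By Fatou's lemma, the terms in \eqref{eqn:chain} have upper limit at most $h(V)$ as $n-k\to\infty$. So the sum is at most $nh(V)+o(n)$.

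Let $\Omega$ be the union of the atoms of $\xi^{V'}$ on which $|t|\le\rho$. Each of them meets $\ll e^{\beta n}$ elements of $\mathcal J_n$. By the $L^1$ ergodic theorem for the information function,
$$\mu(\Omega)h(V')n+o(n)=\int_\Omega H_{\mu_x^{\xi^{V'}}}(T^{-n}\xi)\,d\mu\le\beta n+h(V)n+o(n).$$
Letting $n$ and then $\rho$ tend to infinity, we get $h(V')\le h(V)+\beta$.
\end{proof}

The following lemma is known, see \cite{EinLin2}.

\begin{lem}\label{lem:support}
For every admissible $V$ there is an admissible $V_\mu\subset V$ which is the Zariski closure of the support of $\mu_x^V$ for almost every $x$. Moreover, $\xi^V=\xi^{V_\mu}$ modulo null sets, and so $h(V)=h(V_\mu)$.
\end{lem}
\begin{proof}
Apply the remark in \S~\ref{sec:group}, for each $r$, to the space of polynomials of degree at most $r$ that vanish on the support. It follows that the Zariski closure is almost surely one $\theta$-invariant set $V_\mu\ni1$. By \eqref{eqn:leaf}, the Zariski closed group $\{v:vV_\mu=V_\mu\}$ contains the support of $\mu_x^V$, so it equals $V_\mu$. Zariski closed subgroups of $V$ are connected. The last assertion follows since $\mu_x^V$ is carried by $V_\mu$.
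\end{proof}

We now deduce two of the corollaries from the main theorems.

\begin{proof}[Proof of Corollary~\ref{cor:KY}]
If $\gamma_i>0$, then $h(V_j)>0$ for all $j\ge i$. By \eqref{eqn:main} we get $h(V_j)-h(V_{j-1})=\lambda(V_j)-\lambda(V_{j-1})=d_j\lambda_j$ for $j>i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mass}]
The first claim is \eqref{eqn:main} with $\lambda(U)=3$ and $\lambda(V)=\frac32$. Together with Theorem~\ref{thm:EK} it gives
$$h_\mu(T,V)\le\tfrac32-\mu(X_{\ge M})+\varphi(M)$$
for ergodic $\mu$, and by ergodic decomposition for all invariant $\mu$. So each $\mu_i$ gives mass at least $c-\frac12-\varphi(M)$ to the relatively compact set $X\setminus X_{\ge M}$. We pass to the limit and then let $M\to\infty$.

For sharpness, \cite{Kad} provides invariant measures with entropies tending to $c+\frac32$ and limit mass $c-\frac12$. By Lemma~\ref{lem:monotone}, their entropies along $V$ are at least $c-o(1)$.
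\end{proof}

\subsection{Polynomials on plaques}
\begin{lem}\label{lem:noncon}
Let $V=V_\mu$ be admissible and let $r\ge1$. There is $\kappa>0$, and there are sets $X_0$ of measure arbitrarily close to $1$, with the following properties. The plaques meeting $X_0$ have bounded diameter in $V$. Uniformly for $x\in X_0$, $s>0$ and polynomials $f$ on $V$ of degree at most $r$,
$$\mu_x^{\xi^V}\big(\{xv\in X_0:|f(v)|<s\|f\|\}\big)\ll s^\kappa.$$
\end{lem}
\begin{proof}
All polynomials in this proof have degree at most $r$. Let $i(x)$ be the dimension of the space of those which vanish almost everywhere on $\xi^V(x)$. For $\xi^V_n(x)$ the corresponding dimension is $i(T^{-n}x)$, and this is zero for large $n$ because $V=V_\mu$. Hence $i=0$ almost everywhere.

Call a plaque $A$ \emph{$\delta$-regular} if for every $y\in A$ we have $A\subset yB_{1/\delta}^V$ and
$$\mu_y^{\xi^V}(\{yv:|f(v)|\ge\delta\|f\|\})\ge\delta\quad\text{for all }f.$$
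By compactness of the unit sphere in the space of polynomials, almost every plaque is $\delta$-regular for some $\delta$. Fix $\delta<1$ for which the $\delta$-regular plaques have positive total measure. Choose $\ell$ such that
\begin{equation}\label{eqn:osc}
|f(ww')-f(w)|\le\tfrac\delta2\|f\|\quad\text{for }w\in B^V_{1/\delta},\ w'\in\theta^{-j}(B^V_{1/\delta}),\ j\ge\ell.
\end{equation}
Let $\tau_1(y)$ be the first $k\ge0$ for which $\xi^V(T^ky)$ is $\delta$-regular, and let $\tau_{i+1}(y)$ be the first such $k\ge\tau_i(y)+\ell$. By the ergodic theorem there is a constant $L$ such that almost surely $\tau_i\le Li$ for large $i$. Let $X_0$ be a set on which this holds for all $i\ge i_0$ and on which the plaques have bounded diameter.

Let $x\in X_0$ and $\|f\|=1$. For $xv\in\xi^V(x)$, the polynomial $f_{v,k}(w)=f(v\theta^{-k}(w))$ has norm at least $ce^{-bk}$, where $b>0$ depends only on $r$ and $\alpha$, and $c$ also on $X_0$. We may assume that $s$ is small. Let $n$ be the largest integer with $s\le\frac\delta2ce^{-bn}$. Put $Z=\{xv\in\xi^V(x):|f(v)|<s\}$ and
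$$E_i=\{y\in\xi^V(x):\tau_i(y)\le n\text{ and }\xi^V_{-\tau_i(y)}(y)\text{ meets }Z\}.$$
These sets decrease with $i$, and $E_i$ is a disjoint union of atoms $\xi^V_{-k}(xv)$ with $k=\tau_i(xv)$. By regularity, $|f|\ge\delta\|f_{v,k}\|$ on a proportion at least $\delta$ of such an atom. If $y$ lies in this part, then \eqref{eqn:osc} gives $|f|\ge\frac\delta2\|f_{v,k}\|\ge s$ on $\xi^V_{-\tau_{i+1}(y)}(y)$, so $y\notin E_{i+1}$. Thus $\mu_x^{\xi^V}(E_i)\le(1-\delta)^{i-1}$. Since $Z\cap X_0\subset E_{\lfloor n/L\rfloor}$, the lemma holds with $\kappa=-\log(1-\delta)/(bL)$.
\end{proof}

\section{Transversal measures}\label{sec:trans}
In this section we show that either an admissible group can be enlarged without increasing its defect, or its neighboring leaves can be told apart by an invariant function.

\begin{mydef}\label{def:rigid}
An admissible group $V$ is \emph{rigid} if there are a Borel function $\Phi:X\to[0,1]$ and a set $X'$ of full measure such that, whenever $u\in N_U(V)$ and $x,xu\in X'$,
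$$\Phi(xu)=\Phi(x)\iff u\in V.$$
\end{mydef}

\begin{prop}\label{prop:enlarge}
If an admissible $V$ is not rigid, then there is an admissible $V'\supsetneq V$ with $D(V')\le D(V)$.
\end{prop}

\subsection{The limit measures}
Put $U'=N_U(V)$ and $W=U'/V$, and write $\bar u$ for the image of $u\in U'$ in $W$. Let $\mathcal E$ be the intersection of the $\sigma$-algebras associated with the partitions $\xi_n^V$, taken modulo null sets. It is $T$-invariant. Let $\Phi$ be a function generating $\mathcal E$, and let $\zeta_n$ be the join of $\xi_n^{U'}$ with the partition into level sets of $\Phi$. Modulo null sets, $\zeta_n=T^n\zeta_0$, and $\xi_n^V$ refines $\zeta_n$.

Let $\nu_{n,x}$ be the image of $\mu_x^{\zeta_n}$ under $xu\mapsto\bar u$. It is a probability measure on $W$, and
\begin{equation}\label{eqn:nu}
\nu_{n+1,Tx}=\theta_*\nu_{n,x},\qquad\nu_{n,xu}=(\bar u^{-1})_*\nu_{n,x}\quad\text{for }xu\in\zeta_n(x).
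\end{equation}

\begin{lem}\label{lem:limit}
For almost every $x$ there are $c_n>0$ such that $c_n\nu_{n,x}$ converges vaguely to a nonzero Radon measure $S_x$ on $W$ as $n\to\infty$.
\end{lem}
\begin{proof}
Fix a bounded, continuous and positive probability density $\psi$ on $W$, and give $X\times W$ the measure $\mu\times\psi\,dw$. Consider the measurable partitions with atoms
$$\{(xu,\bar u^{-1}w):xu\in\zeta_n(x)\}.$$
They become coarser as $n$ grows. Since Haar measure on $W$ is left invariant, the conditional expectation of $f\in C_c(W)$, viewed as a function of the second coordinate, is
$$\frac{\int f(t^{-1}w)\psi(t^{-1}w)\,d\nu_{n,x}(t)}{\int\psi(t^{-1}w)\,d\nu_{n,x}(t)}$$
at the point $(x,w)$. By the decreasing martingale theorem, for almost every $(x,w)$ and every $f$ this converges to the integral of $f$ against a probability measure. For almost every $x$ we can fix such a $w$, and we let $1/c_n$ be the denominator. The lemma follows because $\psi$ is continuous and positive.
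\end{proof}

The measure $S_x$ is unique up to a scalar.

\begin{lem}\label{lem:haar}
There is a closed connected $\theta$-invariant subgroup $R\subset W$ such that, for almost every $x$, all $\nu_{n,x}$ are carried by $R$ and $S_x$ is a Haar measure on $R$.
\end{lem}
\begin{proof}
By \eqref{eqn:nu} we have $S_{Tx}\propto\theta_*S_x$, and $S_{xu}\propto(\bar u^{-1})_*S_x$ for $xu\in\bigcup_n\zeta_n(x)$. Taking $u\in V$, we see that the proportionality class of $S_x$ is $\xi_n^V$-measurable for every $n$. So it is $\mathcal E$-measurable, and hence almost surely constant on the atoms of $\zeta_n$. It follows that $\nu_{n,x}$, and therefore $S_x$, is carried by the closed subgroup
$$R_x=\{t\in W:t_*S_x\propto S_x\}.$$

We have $R_{Tx}=\theta(R_x)$. By the remark in \S~\ref{sec:group}, the identity component of $R_x$ is almost surely one $\theta$-invariant group $R$. The distance from $1$ to $R_x\setminus R$ is positive and tends to infinity along forward orbits. By Poincar\'e recurrence it is infinite, that is, $R_x=R$.

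Finally, $t_*S_x=\chi_x(t)S_x$ for a continuous homomorphism $\chi_x:R\to\R_{>0}$. Since $\chi_{T^nx}=\chi_x\circ\theta^{-n}\to1$, recurrence gives $\chi_x=1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:enlarge}}
Let $V'$ be the preimage of $R$ in $U'$. By Lemma~\ref{lem:haar}, $\zeta_n$ refines $\xi_n^{V'}$ modulo null sets. The atoms of $\xi_n^{U'}$ and $\xi_n^V$ exhaust the orbits of $U'$ and $V$. So on a set of full measure we have, for $u\in U'$,
$$u\in V\ \Longrightarrow\ \Phi(xu)=\Phi(x)\ \Longrightarrow\ u\in V'.$$
As $V$ is not rigid, $V'\neq V$.

Put $h'=H_\mu(T^{-1}\xi\,|\,\zeta_0)$, so that $h'\le h(V')$. We will show that $h'-h(V)\ge\beta$, where $\beta=\lambda(V')-\lambda(V)$. Since $T^{-k}\xi\vee\zeta_0=\zeta_{-k}$ for $k\ge0$, the chain rule gives
\begin{equation}\label{eqn:info}
n(h'-h(V))=H_\mu(T^{-n}\xi\,|\,\zeta_0)-H_\mu(T^{-n}\xi\,|\,\xi^V)=\int\operatorname{KL}(\nu_{-n,x}\,\|\,\nu_{0,x})\,d\mu.
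\end{equation}
Here $\operatorname{KL}$ is relative entropy. The second equality holds because both sides are the mutual information of $T^{-n}\xi$ and $\xi^V$ given $\zeta_0$.

Let $B\subset R$ be the exponential image of a ball about $0$, for a Euclidean norm in which the weight spaces are orthogonal. Then $B\subset\theta(B)$. The functions
$$f_k(y)=\log\frac{\nu_{k,y}(\theta(B))}{\nu_{k,y}(B)}$$
are nonnegative, and they tend to $\beta$ almost everywhere by Lemmas~\ref{lem:limit} and~\ref{lem:haar}. Let $\Omega=\{y:\nu_{0,y}(B)=1\}$. If $T^nx\in\Omega$, then $\nu_{-n,x}$ is carried by $\theta^{-n}(B)$. Jensen's inequality and \eqref{eqn:nu} then give
$$\operatorname{KL}(\nu_{-n,x}\,\|\,\nu_{0,x})\ge-\log\nu_{0,x}(\theta^{-n}(B))\ge\sum_{k=1}^nf_k(T^kx).$$
As $\min\{f_k,\beta\}\to\beta$ in $L^1$, we obtain $h'-h(V)\ge\beta\mu(\Omega)$ from \eqref{eqn:info}. Plaques are bounded, so $\mu(\Omega)\to1$ as $B$ grows. \qed

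\begin{cor}\label{cor:reduce}
If \eqref{eqn:main} fails for some admissible group, then there is a rigid admissible $V\ne U$ with $V=V_\mu$ and $h(V)>0$.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:monotone}, \eqref{eqn:main} can fail only if $h(V)>0$ and $D(V)<D(U)$. These two properties pass from $V$ to $V_\mu$. Among the groups which have them and satisfy $V=V_\mu$, choose $V$ of maximal dimension. Clearly $V\neq U$.

Suppose that $V$ is not rigid, and let $V'$ be as in Proposition~\ref{prop:enlarge}. Since $\xi^{V'}=\xi^{V'_\mu}$ modulo null sets, $\mu_x^V$ is carried by $V\cap V'_\mu$. So $V\subset V'_\mu$, and Lemma~\ref{lem:monotone} gives
$$D(V)\le D(V'_\mu)=D(V')-\big(\lambda(V')-\lambda(V'_\mu)\big).$$
As $D(V')\le D(V)$, this forces $V'_\mu=V'$, which contradicts the maximality of $V$.
\end{proof}

\section{The Main Proposition}\label{sec:mainprop}
Fix $V$ as in Corollary~\ref{cor:reduce} and write $h=h(V)$. Let $\mathcal Z$ be the Zariski closure of $VP$ in $G$, and let
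$$Q=\{g\in G:g\mathcal Z=\mathcal Z\}.$$
This is a Zariski closed subgroup of $G$ containing $V$ and $\alpha$. It is proper, since $\dim\mathcal Z<\dim G$.

\begin{prop}\label{prop:main}
There is $c_1>0$ with the following property. For every $\sigma>0$ there is a compact set $\widetilde Y\subset G$, whose image $Y\subset X$ has positive measure, such that the following holds for all large $n$. Among any $e^{\sigma n}$ or more elements of $\widetilde Y$ whose images lie in one $V$-orbit, there are two, $g$ and $g'$, with
$$\dist(g,g')<\tfrac12\quad\text{and}\quad\dist(g^{-1}g',Q)\le e^{-c_1n}.$$
\end{prop}

It is important that $c_1$ does not depend on $\sigma$. The typical points of a single plaque need about $e^{hn}$ Bowen $n$-balls to cover them. We will see that rigidity allows us to cover many plaques together with hardly more balls. Two plaques must then share a ball, and this forces the conclusion.

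\subsection{Covers along a leaf}
The first lemma requires neither rigidity nor ergodicity.

\begin{lem}\label{lem:cover}
Let $V$ be any admissible group, and let $\nu$ be a $T$-invariant probability measure for which the limit in \eqref{eqn:def} is almost surely at most $s$. Let $\epsilon>0$. For all large $m$ there is a compact set $K$ with $\nu(K)>1-\epsilon/2$ such that, for every $y\in K$, the set
$$\theta^m\big(\{v\in V:\dist(v,1)\le1,\ yv\in K\}\big)$$
can be covered by at most $e^{(s+\epsilon)m}$ open balls in $G$ of radius $\frac12$.
\end{lem}
\begin{proof}
For large $m$ we have $\theta^{-m}(B^V_{1/4})\subset B^V_1$, and we can choose $K$ so that \eqref{eqn:leaf} holds on $K$ and
$$\nu_y^V(\theta^{-m}(B^V_{1/4}))\ge e^{-(s+\epsilon)m}\nu_y^V(B_3^V)\quad\text{for }y\in K.$$
Let $\{\theta^m(v_i)\}$ be a maximal $\frac12$-separated subset of the set in question. The sets $v_i\theta^{-m}(B^V_{1/4})$ are disjoint and lie in $B_2^V$. By \eqref{eqn:leaf}, and since $v_iB_3^V\supset B_2^V$, each has $\nu_y^V$-measure at least $e^{-(s+\epsilon)m}\nu_y^V(B_2^V)$. This bounds their number.
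\end{proof}

\begin{lem}\label{lem:block}
Let $\epsilon>0$. For all large $m$ there are a compact set $K$ with $\mu(K)>1-\epsilon/2$ and a number $\delta>0$ such that the following holds. Let $A\subset G$ have diameter at most $1$. Suppose that its image in $X$ lies in $K$ and in one $V$-orbit, and that $\dist(g^{-1}g',N_U(V))\le\delta$ for all $g,g'\in A$. Then $A\alpha^m$ can be split into at most $e^{(h+\epsilon)m}$ sets of diameter at most $1$.
\end{lem}
\begin{proof}
Take $K$ from Lemma~\ref{lem:cover}. By Lusin's theorem we may shrink it so that $K\subset X'$ and $\Phi|_K$ is continuous, where $X'$ and $\Phi$ are as in Definition~\ref{def:rigid}.

Suppose that $A_j$ is a counterexample for $\delta=1/j$, and pick $g_j\in A_j$. Along a subsequence, $\Gamma g_j\to y\in K$, and the closures of $g_j^{-1}A_j$ converge in the Hausdorff metric to a compact set $A_\infty\subset N_U(V)$. The function $\Phi$ is constant on the image of each $A_j$. So every $u\in A_\infty$ satisfies $yu\in K$ and $\Phi(yu)=\Phi(y)$, and rigidity gives $u\in V$.

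By Lemma~\ref{lem:cover}, $\theta^m(A_\infty)$ is covered by at most $e^{(h+\epsilon)m}$ open balls of radius $\frac12$. For large $j$ the same balls cover $\theta^m(g_j^{-1}A_j)$, which is a left translate of $A_j\alpha^m$. This is a contradiction.
\end{proof}

\subsection{Restrictions on the divergence of nearby leaves}
A chain from $V$ to $U$ as in \S~\ref{sec:group} provides weight vectors $\mathbf y_1,\dots,\mathbf y_q$, of weights $\beta_1,\dots,\beta_q$, such that each $u\in U$ is uniquely of the form
$$u=v\exp(\pi_1(u)\mathbf y_1)\cdots\exp(\pi_q(u)\mathbf y_q),\qquad v\in V.$$
The map $\pi=(\pi_1,\dots,\pi_q)$ is a polynomial submersion with fibers $Vu$, and $\pi_l\circ\theta=e^{\beta_l}\pi_l$.

For $v$ in a bounded subset of $V$ and $g\in G$ close to $1$ we write
$$g^{-1}v=\phi_g(v)p,\qquad\phi_g(v)\in U,\quad p\in P.$$
Then $p\to1$ as $g\to1$, uniformly in $v$. This factorization is a block $LU$ decomposition, so
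\begin{equation}\label{eqn:fl}
\pi_l(\phi_g(v))=f_l(g,v)/\Delta(g,v)
\end{equation}
for polynomials $f_l$ and $\Delta$ on $G\times V$ with $\Delta(1,v)=1$. The polynomials $f_l(g,\cdot)$ measure the distance between the leaves $xV$ and $xgV$ in the unstable direction. Away from the places where they are unusually small, the leaves separate along the normalizer.

\begin{lem}\label{lem:drift}
Let $\eta,\rho,\delta>0$ and put $\eta'=3\eta\lambda_+/\lambda_-$. The following holds for all large $n$. Let $\dist(g,1)\le e^{-\eta'n}$ and $v,v'\in B_\rho^V$, and assume that
\begin{equation}\label{eqn:nocross}
|f_l(g,v)|\ge e^{-\eta n}\|f_l(g,\cdot)\|\quad\text{for all }l.
\end{equation}
If $k\ge0$ and $\dist(\theta^k(v^{-1}gv'),1)\le1$, then
$$\dist\big(\theta^k(v^{-1}gv'),N_U(V)\big)\le\delta\quad\text{and}\quad\|f_l(g,\cdot)\|\ll e^{\eta n-\lambda_-k}\ \text{ for all }l.$$
\end{lem}
\begin{proof}
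Put $u=\theta^k(v'^{-1}\phi_g(v))\in U$. The inverse of $\theta^k(v^{-1}gv')$ is $u\,\theta^k(p)$, and $\theta^k(p)\to1$ as $n\to\infty$. So $u$ is bounded, and
\begin{equation}\label{eqn:bounded}
e^{\beta_lk}|\pi_l(\phi_g(v))|=|\pi_l(u)|\ll1.
\end{equation}
Together with \eqref{eqn:nocross}, this gives the second assertion.

For the first, suppose to begin with that $k\le2\eta n/\lambda_-$. Then $\theta^k(v^{-1}gv)$ is within $O(e^{\lambda_+k-\eta'n})=o(1)$ of the identity. Hence $\theta^k(v^{-1}gv')=\theta^k(v^{-1}gv)\theta^k(v^{-1}v')$ is within $o(1)$ of $V$.

Now let $k>2\eta n/\lambda_-$, and fix $\mathbf z\in\Lie V$ of some weight $\beta$. We differentiate
$$t\mapsto\pi\big(\theta^k(\phi_g(v\exp t\mathbf z))\big)$$
at $t=0$ in two ways. By \eqref{eqn:fl}, \eqref{eqn:nocross} and \eqref{eqn:bounded}, the $l$-th coordinate of the derivative is $\ll e^{\beta_lk}\|f_l(g,\cdot)\|\ll e^{\eta n}$.

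On the other hand, $g^{-1}v\exp(t\mathbf z)=\phi_g(v)\exp(t\Ad(p)\mathbf z)\,p$. Let $\mathbf z'$ be the projection of $\Ad(p)\mathbf z$ to $\Lie U$ along $\Lie P$. The derivative is then
$$e^{\beta k}\frac d{dt}\Big|_{t=0}\pi(u\exp t\mathbf z''),\qquad\mathbf z''=e^{-\beta k}\theta^k(\mathbf z').$$
Since $p\in P$ tends to $1$, the vector $\mathbf z'-\mathbf z$ tends to $0$ and involves only weights at most $\beta$. Hence $\mathbf z''\to\mathbf z$, uniformly in $k$.

Comparing the two computations, and using $\beta k\ge2\eta n$, we find that $\frac d{dt}\big|_{t=0}\pi(u\exp t\mathbf z)\to0$. Every limit point $u_\infty$ of $u$ as $n\to\infty$ therefore satisfies $\Ad(u_\infty)\mathbf z\in\Lie V$. This holds for all $\mathbf z$ in a basis of $\Lie V$, so $u_\infty\in N_U(V)$.
\end{proof}

\subsection{Proof of the Main Proposition}
Let $\kappa$ be given by Lemma~\ref{lem:noncon} for the largest degree of the $f_l$. For $\epsilon>0$ put
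$$b=4+\log C_0,\qquad\eta=2b\epsilon/\kappa,\qquad\eta'=3\eta\lambda_+/\lambda_-.$$
We fix $\epsilon$ so small that $\eta<\lambda_-/2$ and $b\epsilon+\eta'\dim G<\sigma$. Let $m>1/\epsilon$, $K$ and $\delta$ be as in Lemma~\ref{lem:block}. It suffices to treat multiples $n$ of $m$.

By the ergodic theorem for $T^m$ and Markov's inequality, the frequency of visits to $X\setminus K$ under $T^m$ is less than $\epsilon$ on a set of measure at least $\frac12$. Take $X_0$ as in Lemma~\ref{lem:noncon} with $\mu(X_0)>\frac34$. By Egorov's theorem there is a set $X_1\subset X_0$ of positive measure such that, for all large $n$ and all $y\in X_1$,
\begin{gather}
\#\{0\le j<n/m:T^{jm}y\notin K\}\le\epsilon n/m,\label{eqn:visits}\\
\mu_y^{\xi^V}\big(y\,\theta^{-n}(B^V_2)\big)\le e^{-(h-\epsilon)n}.\label{eqn:bowen}
\end{gather}
Choose $\widetilde Y$ so that $Y\subset X_1$ and $\mu_x^{\xi^V}(X_1)\gg1$ for $x\in Y$.

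Suppose that $e^{\sigma n}$ elements are given as in the proposition. By the pigeonhole principle we can select $J=\lceil e^{b\epsilon n}\rceil$ of them, say $g_1,\dots,g_J$, at mutual distances at most $e^{-\eta'n}$. Put $x_i=\Gamma g_i$. Let $\mathcal V_i$ be the set of $v\in V$ for which $x_iv\in\xi^V(x_i)\cap X_1$ and \eqref{eqn:nocross} holds for every $g=g_i^{-1}g_j$, $1\le j\le J$. By Lemma~\ref{lem:noncon}, the last condition removes a set of measure $\ll Je^{-\kappa\eta n}=o(1)$. Hence
\begin{equation}\label{eqn:large}
\mu_{x_i}^{\xi^V}(x_i\mathcal V_i)\gg1.
\end{equation}

Let $\mathcal A=\bigcup_ig_i\mathcal V_i$. We claim that $\mathcal A\alpha^n$ can be split into
\begin{equation}\label{eqn:count}
\ll2^{n/m}e^{(h+\epsilon)n}C_0^{\epsilon n}\le e^{(h+(b-2)\epsilon)n}
\end{equation}
sets of diameter at most $1$. First we split $\mathcal A$ into boundedly many sets of diameter at most $1$, and each of these into at most $2^{n/m}$ parts according to the set of times appearing in \eqref{eqn:visits}.

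Suppose inductively that $A\subset\mathcal A\alpha^k$ is a set of diameter at most $1$ obtained at time $k$, where $m$ divides $k$. Its image in $X$ is either contained in $K$ or disjoint from $K$. In the second case we split $A\alpha^m$ into $C_0^m$ sets, and this happens for at most $\epsilon n/m$ steps. In the first case, two elements $g_iv\alpha^k$ and $g_jv'\alpha^k$ of $A$ differ by $\theta^k(v^{-1}g_i^{-1}g_jv')$, which by Lemma~\ref{lem:drift} is within $\delta$ of $N_U(V)$. So Lemma~\ref{lem:block} splits $A\alpha^m$ into at most $e^{(h+\epsilon)m}$ sets. This proves the claim.

By \eqref{eqn:bowen} and \eqref{eqn:large}, each set $g_i\mathcal V_i\alpha^n$ meets $\gg e^{(h-\epsilon)n}$ of the final sets. Now $Je^{(h-\epsilon)n}$ exceeds the bound \eqref{eqn:count} by a factor of at least $e^{\epsilon n}$. So one of the final sets contains points $g_iv\alpha^n$ and $g_jv'\alpha^n$ with $i\ne j$. For $g=g_i^{-1}g_j$, Lemma~\ref{lem:drift} with $k=n$ gives
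$$\max_l\|f_l(g,\cdot)\|\ll e^{-\lambda_-n/2}.$$

If $g$ is close to $1$ and all $f_l(g,\cdot)$ vanish, then $g^{-1}B_1^VP\subset VP$. Thus $g^{-1}\mathcal Z\subset\mathcal Z$, and equality holds because descending chains of Zariski closed sets terminate. So $g\in Q$. The \L ojasiewicz inequality \cite[\S~2.6]{BCR} now yields $\dist(g,Q)\ll\max_l\|f_l(g,\cdot)\|^{c}$ near $1$, with $c>0$ depending only on $G$, $\alpha$ and $V$. The proposition follows with $c_1=c\lambda_-/3$. \qed

\section{Proofs of Theorems~\ref{thm:prime} and~\ref{thm:dense}}\label{sec:mainthm}
Throughout this section we assume that \eqref{eqn:main} fails, and we let $V$, $h>0$ and $Q$ be as in \S~\ref{sec:mainprop}. For $x=\Gamma\tilde x$ we write $\Stab(x)=\tilde x^{-1}\Gamma\tilde x$. On matrices, $\|\cdot\|$ is the operator norm.

\subsection{Nearly algebraic returns}
\begin{prop}\label{prop:returns}
There is $c_2>0$ such that, for every $C>0$, almost every $x$ and all large $N$, at least $e^{hN/4}$ elements $g\in\Stab(x)$ satisfy
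\begin{equation}\label{eqn:returns}
\|g\|\le e^{c_2N}\quad\text{and}\quad\inf_{g'\in Q}\|g-g'\|\le e^{-CN}.
\end{equation}
\end{prop}
\begin{proof}
Let $C'$ be a large integer. We use Proposition~\ref{prop:main} with $\sigma=h/(8C')$ and $n=C'N$. By the ergodic theorem, $\mu_y^{\xi_N^V}(\xi^V(y))=e^{-hN+o(N)}$ almost surely. Shrinking $Y$, we may thus assume that
$$\mu_y^{\xi_N^V}(yB_1^V)\le e^{-3hN/4}\quad\text{for all }y\in Y\text{ and }N\ge N_0.$$
We have $\Stab(Tx)=\theta(\Stab(x))$ and $\theta(Q)=Q$. So by ergodicity it is enough to treat almost every $x\in Y$, at the cost of changing $c_2$ and $C$ by $1$.

The set of $x\in Y$ with $\mu_x^{\xi_N^V}(Y)<N^{-2}$ has measure at most $N^{-2}$. By the Borel--Cantelli lemma, for almost every $x\in Y$ and large $N$ there are $1$-separated elements $w_1,\dots,w_I\in V$ with
$$xw_i\in Y\cap\xi_N^V(x)\quad\text{and}\quad I\ge e^{hN/2}.$$
For large $N$ there is also a $k\in[N,2N]$ for which the plaque of $T^{-k}x$ has diameter less than a fixed constant. As $\xi_N^V(x)\subset\xi_k^V(x)$, we get $\|w_i^{\pm1}\|\le e^{c_2N/3}$, with $c_2$ depending only on $\alpha$.

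Let $g_i\in\widetilde Y$ be a lift of $xw_i$. We join $i$ and $j$ by an edge if $g_i$ and $g_j$, in some order, satisfy the conclusion of Proposition~\ref{prop:main}. Every independent set in this graph has fewer than $e^{hN/8}$ vertices. Hence some vertex $i$ has at least $e^{hN/4}$ neighbors $j$. The elements
$$w_ig_i^{-1}g_jw_j^{-1}$$
lie in $\Stab(x)$. They are distinct, since the $w_j$ are $1$-separated while the $g_j$ are at mutual distances less than $1$. Their norms are at most $e^{c_2N}$. Since $V\subset Q$, they are within $e^{c_2N-c_1C'N}$ of $Q$, and this is at most $e^{-CN}$ if $C'$ is large enough.
\end{proof}

\subsection{Zariski dense measures}
Let $f_Q$ be a polynomial on $G$ whose zero set is $Q$.

\begin{lem}\label{lem:dioph}
If $\mu$ is Zariski dense, then there is $C_1$ such that, for almost every $x$,
$$|f_Q(g)|\gg_x\|g\|^{-C_1}\quad\text{for all noncentral }g\in\Stab(x).$$
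\end{lem}
\begin{proof}
Let $\tilde\mu$ be the $\Gamma$-invariant lift of $\mu$ to $G$. Let $\mathcal F$ be the space of polynomials on $G$ of degree at most $r$, with some Euclidean norm. Here $r$ is so large that $\mathcal F$ contains all the functions $f_\gamma(g)=f_Q(g^{-1}\gamma g)$, $\gamma\in G$. Apply Lemma~\ref{lem:noncon} to $U_\mu^+$, and to $U_\mu^-$ with $T^{-1}$ in place of $T$. Let $\kappa$ be the smaller of the two exponents, and let $\Omega\subset G$ be a compact set whose image lies in both sets $X_0$. Countably many such $\Omega$ cover $G$ up to a null set.

Regard the members $\mathbf z$ of fixed bases of $\Lie U_\mu^\pm$ as left-invariant vector fields. A plaque meeting $X_0$ has boundedly many lifts meeting $\Omega$. On each lift, $|\mathbf zf|$ is bounded by a constant times the norm of the restriction of $f$ to the leaf. So Lemma~\ref{lem:noncon} gives
\begin{equation}\label{eqn:ratio}
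\tilde\mu(\{g\in\Omega:|f(g)|<t|\mathbf zf(g)|\})\ll t^\kappa\quad\text{for }f\in\mathcal F,\ t>0.
\end{equation}
These vector fields generate $\Lie G$, and $\mathcal F$ is a finite-dimensional, translation invariant space of analytic functions. Hence there is $j_0\ge1$ such that
$$\|f\|\ll\max_{0\le j\le j_0}\ \max_{\mathbf z_1,\dots,\mathbf z_j}|\mathbf z_1\cdots\mathbf z_jf(g)|\quad\text{for }f\in\mathcal F,\ g\in\Omega.$$
If $|f(g)|<s\|f\|$ with $s$ small, then one step in a chain of derivatives attaining the maximum increases the absolute value at $g$ by a factor $\gg s^{-1/j_0}$. Applying \eqref{eqn:ratio} to the finitely many derivatives of $f$, we get
\begin{equation}\label{eqn:global}
\tilde\mu(\{g\in\Omega:|f(g)|<s\|f\|\})\ll s^{\kappa/j_0}.
\end{equation}

If $f_\gamma=0$, then $\gamma$ lies in the intersection of all conjugates of $Q$. This is a proper closed normal subgroup, so $\gamma$ is central. The center of $G$ is finite, and the noncentral elements of $\Gamma$ stay away from it. A continuous semialgebraic function on a closed semialgebraic set grows at most polynomially \cite[\S~2.6]{BCR}, so $\|f_\gamma\|^{-1}\ll\|\gamma\|^{O(1)}$ for these elements. Comparing volumes, we also see that $\Gamma$ has $\ll R^{O(1)}$ elements of norm at most $R$.

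By \eqref{eqn:global} and the Borel--Cantelli lemma, if $C_1$ is large, then almost every $\tilde x\in\Omega$ satisfies $|f_\gamma(\tilde x)|\ge\|\gamma\|^{-C_1}$ for all but finitely many noncentral $\gamma\in\Gamma$. By \eqref{eqn:global} again, almost surely $f_\gamma(\tilde x)\ne0$ for the others.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
For large $N$, some of the elements $g$ in Proposition~\ref{prop:returns} are noncentral. They satisfy $|f_Q(g)|\le e^{-CN+O(N)}$, with an implicit constant independent of $C$. For large $C$ this contradicts Lemma~\ref{lem:dioph}.
\end{proof}

\subsection{Lattices of prime dimension}
\begin{proof}[Proof of Theorem~\ref{thm:prime}]
We first show that $Q$ spans a proper subalgebra $\mathcal B$ of $M_d(\R)$. Otherwise $Q$ acts irreducibly on $\mathbb C^d$. By Clifford's theorem, $\mathbb C^d$ is then a direct sum of irreducible $\Lie Q$-modules of equal dimension. This dimension is not $1$, because $\Lie Q$ contains nonzero nilpotent matrices. As $d$ is prime, the complexification of $\Lie Q$ is a proper irreducible, and hence semisimple, subalgebra of $\mathfrak{sl}_d(\mathbb C)$.

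By a theorem of Gabber \cite[Theorem~1.6]{Kat}, for prime $d$ such a subalgebra is $\mathfrak{sl}_2$ in its $d$-dimensional irreducible representation, or $\mathfrak{so}_d$, or $\mathfrak g_2$ with $d=7$. In each case $d$ is odd and a nondegenerate quadratic form is preserved. So $\mathbf a\in\Lie Q$ has the eigenvalue $0$, contrary to the hypothesis.

Fix a large integer $b$, put $L=b^{d^2}$, and then fix $C$ large in terms of $L$. Implicit constants in exponents below depend only on $\alpha$. By Proposition~\ref{prop:returns} and the invariance of $\mu$, there is a compact set $K\subset X$ with the following property. For every large $N$ there is $x=\Gamma\tilde x$ such that the points $T^{tN}x$, $t=1,\dots,L$, all lie in $K$ and satisfy the conclusion of that proposition for this $N$.

Put $\tilde x_t=\tilde x\alpha^{tN}$, and let $\Delta_t$ be the set of $\gamma\in\SL_d(\Z)$ for which $\tilde x_t^{-1}\gamma\tilde x_t$ satisfies \eqref{eqn:returns}. Then $|\Delta_t|\ge e^{hN/4}$. For an interval $I\subset\{1,\dots,L\}$, let $\mathcal A_I\subset M_d(\Q)$ be the unital algebra generated by the sets $\Delta_t$, $t\in I$. It is spanned by words of length at most $d^2$ in the generators.

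This algebra is proper. Indeed, since $\alpha\in Q$, the conjugates of these words by $\tilde x$ have norm at most $e^{O(LN)}$ and lie within $e^{-CN+O(LN)}$ of $\mathcal B$. The determinant of any $d^2$ such words, viewed as vectors in $M_d(\R)$, is an integer and is unchanged by conjugation. Its absolute value is at most $e^{-CN+O(LN)}<1$, so it vanishes.

The least dimension of $\mathcal A_I$ over intervals with $|I|=b^i$ is a nondecreasing function of $i\in\{0,\dots,d^2\}$, with values in $\{1,\dots,d^2\}$. So it takes the same value at some $i$ and $i+1$. Put $\ell=b^i$, and let $I$ be a minimizing interval of length $b\ell$. Then $\mathcal A=\mathcal A_I$ equals $\mathcal A_{I'}$ for every subinterval $I'\subset I$ of length $\ell$.

For $t\in I$, choose a basis of $\Z^d$ whose image under $\tilde x_t$ is bounded. This is possible because $T^{tN}x\in K$. Taking $I'\ni t$, we see that
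\begin{equation}\label{eqn:height}
\text{in this basis, $\mathcal A$ is spanned by integer matrices of norm at most $e^{O(\ell N)}$.}
\end{equation}

Suppose first that $\mathcal A$ is simple, say $\mathcal A\cong M_k(\mathbb D)$ for a division algebra $\mathbb D$. Then $k\dim_\Q\mathbb D$ divides the prime $d$. As $\mathcal A$ is proper, $k=1$. The dimension of $\mathbb D$ over its center is a square, so $\mathcal A$ is a number field. The elements of $\Delta_t$ are units of this field, all of whose conjugates have modulus at most $e^{c_2N}$. The number of units whose conjugates have modulus at most $2$ is bounded in terms of $d$. The logarithmic embedding therefore gives $|\Delta_t|\ll N^{d-1}$, which is a contradiction.

So $\mathcal A$ is not simple. We claim that there is a rational subspace $0\ne F\subsetneq\Q^d$ which, for each $t\in I$, is spanned by integer vectors of size $e^{O(\ell N)}$ in the basis of \eqref{eqn:height}.

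If the radical of $\mathcal A$ is nonzero, let $F$ be the span of the images of its elements. The radical is the kernel of the trace form on $\mathcal A$, so the bound follows from \eqref{eqn:height} and Cramer's rule. If $\mathcal A$ is semisimple, let $F$ be the image of a fixed primitive central idempotent. By Cramer's rule, the center of $\mathcal A$ is spanned by integer matrices of norm $e^{O(\ell N)}$. It is generated as an algebra by a combination $z$ of these with bounded integer coefficients. Then $F$ is the kernel of $f(z)$ for some irreducible factor $f$ of the characteristic polynomial of $z$, and the bound follows again.

Let $\mathbf w$ be the exterior product of a basis of $F\cap\Z^d$. By the claim and the compactness of $K$,
$$1\ll\|\mathbf w\tilde x_t\|\le e^{O(\ell N)}\quad\text{for all }t\in I.$$
At the middle of $I$, some eigencomponent of $\mathbf w\tilde x_t$ for $\alpha$ has norm $\gg1$. The logarithm of its eigenvalue is a sum of $\dim F$ of the $a_i$, which is nonzero by hypothesis. Hence $\|\mathbf w\tilde x_t\|\gg e^{cb\ell N}$ at one of the ends of $I$, where $c>0$ depends only on $\alpha$. If $b$ was chosen large enough, this is a contradiction for large $N$.
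\end{proof}

\section{Slices of invariant sets}\label{sec:slice}
It remains to pass from measures to sets. We use the following form of the variational principle along $V$.

\begin{lem}\label{lem:var}
Let $V$ be admissible, and let $F\subset X$ be compact with $T(F)\subset F$. Suppose that $h_\nu(T,V)\le s$ for every ergodic $\nu$ carried by $F$. Then, for every $x\in X$, a $2$-separated subset of $\theta^n(\{v\in B_1^V:xv\in F\})$ has at most $e^{(s+o(1))n}$ elements.
\end{lem}
\begin{proof}
Suppose that $\theta^n(\mathcal V_n)$ are such subsets, with $|\mathcal V_n|\ge e^{s'n}$ along a subsequence for some $s'>s$. We may assume that
$$\frac1{n|\mathcal V_n|}\sum_{v\in\mathcal V_n}\sum_{k=0}^{n-1}\delta_{T^k(xv)}$$
converges to a $T$-invariant probability measure $\nu$ on $F$. Let $\epsilon>0$, and take $m>1/\epsilon$ and $K$ from Lemma~\ref{lem:cover}. Since $K$ is compact and the covering balls are open, the conclusion of that lemma remains true when $K$ is replaced by a small open neighborhood $O$. This is the same limiting argument as in Lemma~\ref{lem:block}.

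For large $n$ the measures above give mass less than $\epsilon$ to $X\setminus O$. By averaging and Markov's inequality, there is a residue class modulo $m$ with the following property. For at least half of the $v\in\mathcal V_n$, we have $T^k(xv)\notin O$ for at most $2\epsilon n/m$ times $k<n$ in this class.

We now split this half of $\mathcal V_n$ block by block, as in the proof of \eqref{eqn:count}. This shows that $|\mathcal V_n|\ll2^{n/m}e^{(s+\epsilon)n}C_0^{2\epsilon n}$. For small $\epsilon$ this contradicts $s'>s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slice}]
By Corollary~\ref{cor:mass} and the variational principle, Lemma~\ref{lem:var} applies with $s=\max\{0,h_{\rm top}(T|_F)-\frac32\}$. Since $\theta$ multiplies $V$ by $e^{3/2}$, the upper box dimension is at most $\frac23s$.

For the second assertion, let $K_j$ be compact sets exhausting $X$, and let $F_j$ be the set of points whose forward orbits stay in $K_j\cap X_{\ge M}$. Theorem~\ref{thm:EK} and the variational principle give $h_{\rm top}(T|_{F_j})\le2+\varphi(M)$. The set in question is the union of the countably many sets $\theta^{-k}(\{v\in V:T^k(x)v\in F_j\})$, and each of these has Hausdorff dimension at most $\frac13+\frac23\varphi(M)$.
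\end{proof}

\begin{thebibliography}{99}
\bibitem{BKPW} B.~B\'ar\'any, A.~K\"aenm\"aki, A.~Py\"or\"al\"a and M.~Wu, Scaling limits of self-conformal measures, preprint (2023).
\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{Duf} L.~Dufloux, Hausdorff dimension of limit sets, \emph{Geom. Dedicata} 191 (2017).
\bibitem{EinKad} M.~Einsiedler and S.~Kadyrov, Entropy and escape of mass for $\SL_3(\Z)\backslash\SL_3(\R)$, \emph{Israel J. Math.} 190 (2012).
\bibitem{EinKat} M.~Einsiedler and A.~Katok, Invariant measures on $G/\Gamma$ for split simple Lie groups $G$, \emph{Comm. Pure Appl. Math.} 56 (2003).
\bibitem{EKL} M.~Einsiedler, A.~Katok and E.~Lindenstrauss, Invariant measures and the set of exceptions to Littlewood's conjecture, \emph{Ann. of Math.} 164 (2006).
\bibitem{EinLin2} M.~Einsiedler and E.~Lindenstrauss, On measures invariant under diagonalizable actions: the rank-one case and the general low-entropy method, \emph{J. Mod. Dyn.} 2 (2008).
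\bibitem{EinLin} M.~Einsiedler and E.~Lindenstrauss, Diagonal actions on locally homogeneous spaces, in \emph{Homogeneous Flows, Moduli Spaces and Arithmetic}, Clay Math. Proc. 10, 2010.
\bibitem{EinLin3} M.~Einsiedler and E.~Lindenstrauss, Rigidity of non-maximal torus actions, unipotent quantitative recurrence, and Diophantine approximations, preprint (2023).
\bibitem{Fur} H.~Furstenberg, Intersections of Cantor sets and transversality of semigroups, in \emph{Problems in Analysis}, Princeton Univ. Press, 1970.
\bibitem{Hoc} M.~Hochman, On self-similar sets with overlaps and inverse theorems for entropy, \emph{Ann. of Math.} 180 (2014).
\bibitem{HocRap} M.~Hochman and A.~Rapaport, Hausdorff dimension of planar self-affine sets and measures with overlaps, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{JorRap} T.~Jordan and A.~Rapaport, Dimension of ergodic measures projected onto self-similar sets with overlaps, \emph{Proc. Lond. Math. Soc.} 122 (2021).
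\bibitem{Kad} S.~Kadyrov, Positive entropy invariant measures on the space of lattices with escape of mass, \emph{Ergodic Theory Dynam. Systems} 32 (2012).
\bibitem{KKLM} S.~Kadyrov, D.~Kleinbock, E.~Lindenstrauss and G.~A.~Margulis, Singular systems of linear forms and non-escape of mass in the space of lattices, \emph{J. Anal. Math.} 133 (2017).
\bibitem{Kat} N.~M.~Katz, \emph{Exponential Sums and Differential Equations}, Ann. of Math. Stud. 124, Princeton Univ. Press, 1990.
\bibitem{LedXie} F.~Ledrappier and J.-S.~Xie, Vanishing transverse entropy in smooth ergodic theory, \emph{Ergodic Theory Dynam. Systems} 31 (2011).
\bibitem{LedYou} F.~Ledrappier and L.-S.~Young, The metric entropy of diffeomorphisms. II, \emph{Ann. of Math.} 122 (1985).
\bibitem{LPX} J.~Li, W.~Pan and D.~Xu, On the dimension of limit sets on $\mathbb P(\R^3)$ via stationary measures: the theory and applications, preprint (2023).
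\bibitem{Lin} E.~Lindenstrauss, Invariant measures and arithmetic quantum unique ergodicity, \emph{Ann. of Math.} 163 (2006).
\bibitem{MarTom} G.~A.~Margulis and G.~M.~Tomanov, Invariant measures for actions of unipotent groups over local fields on homogeneous spaces, \emph{Invent. Math.} 116 (1994).
\bibitem{Mor} R.~Mor, Upper bounds for the entropy in the cusp for one-parameter diagonal flows on $\SL_d(\R)/\SL_d(\Z)$, arXiv:2309.01665.
\bibitem{Rat} M.~Ratner, Horocycle flows, joinings and rigidity of products, \emph{Ann. of Math.} 118 (1983).
\bibitem{ShaYan} N.~A.~Shah and P.~Yang, An upper bound of the Hausdorff dimension of singular vectors on affine subspaces, \emph{Trans. Amer. Math. Soc. Ser. B} 11 (2024).
\bibitem{Shm} P.~Shmerkin, On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, \emph{Ann. of Math.} 189 (2019).
\bibitem{Sol} O.~N.~Solan, Parametric geometry of numbers with general flow, arXiv:2106.01707.
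\bibitem{Wu} M.~Wu, A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets, \emph{Ann. of Math.} 189 (2019).
\end{thebibliography}
\end{document}
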